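\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\subparagraph{\textmd{\textit{#1}}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{open}{Open problem}
\numberwithin{equation}{section}
\title{\bf Finite time extinction for the wave equation with cubic damping in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
We consider the wave equation with damping $u_t^3$ in three space dimensions. In a bounded domain the energy of every solution decays at least as fast as $1/t$. For the analogous finite dimensional systems this rate is exact for all nonzero solutions.

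We prove that, in every three dimensional domain, the wave equation has nonzero finite energy solutions that vanish identically after a finite time. Hence no lower bound of any kind holds for all nonzero solutions, and backward uniqueness fails. For this equation, the result answers a question of A.~Haraux.

\medskip\noindent{\bf Mathematics Subject Classification:} 35L71, 35B40, 35A02, 35C20.
\end{abstract}

\section{Introduction}

The equation $u'+|u|^\alpha u=0$, with $\alpha>0$, can be integrated explicitly, and the formula shows two things. All solutions satisfy $|u(t)|\le(\alpha t)^{-1/\alpha}$, whatever their initial value, and all nonzero solutions are asymptotic to this bound. The second fact persists for finite dimensional systems $u''+Au+|u'|^\alpha u'=0$ with $A$ symmetric and positive, because their energy satisfies $E'\ge-CE^{1+\alpha/2}$.

The situation is much less clear for the Dirichlet problem
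\begin{equation}\label{eq:alpha}
u_{tt}-\Delta u+|u_t|^\alpha u_t=0
\end{equation}
in a bounded domain of $\re^N$. The upper bound $E(t)\le Ct^{-2/\alpha}$ is classical when $(N-2)\alpha\le4$ (see \cite{Na,HZ}, and \cite{HT} for larger exponents). Ghisi, Gobbino and Haraux \cite{GGH} showed that it holds with a constant independent of the data when a suitable restoring force is added. They ask whether it is optimal, and they trace the difficulty back to \eqref{eq:alpha}, where the dissipation $\int|u_t|^{\alpha+2}$ is not controlled by the energy.

In \cite[Problem~4.1]{HPr} Haraux splits this problem into two questions. Is there a solution of \eqref{eq:alpha} whose energy behaves as $t^{-2/\alpha}$? Is there a nonzero solution whose energy does not? He records both as open for every domain and every $\alpha$. The partial results described there all point toward slow decay. They are the lower bound $ct^{-3/\alpha}$ for regular solutions in dimension one \cite{H09}, weaker polynomial bounds for strong solutions in higher dimension, and the optimality of the rate for a string damped at the boundary \cite{VM}.

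In this paper we answer the second question for the model equation
\begin{equation}\label{eq:main}
u_{tt}-\Delta u+u_t^3=0,\qquad x\in\Omega\subseteq\re^3,
\end{equation}
which lies inside the range of the classical upper bound. We prove in Theorem~\ref{thm:main} and Corollary~\ref{cor:domain} that \emph{in every domain there are nonzero finite energy solutions that vanish in finite time}.

Our starting point is the discovery by Joly, M\'etivier and Rauch \cite{JMR} that superlinear damping absorbs high frequency oscillations as they focus at a point (see also \cite{CR}). The absorption leaves a small remainder. We have to remove it exactly, by means of other waves with much less energy, whose remainders must be removed in turn. Three observations make this possible.
\begin{itemize}
\item A cloud of weak waves of very high frequency, which we call a \emph{gas}, acts on slower waves as a linear damping $3bu_t$. There is much freedom in the choice of $b$, because each wave can be sent to a focus at the place where we want it to disappear.
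\item A narrow focusing wave can be damped to any given order by a transversal gas of arbitrarily small energy.
\item Where $u_t\ne0$, a small error can be cancelled exactly by changing $b$.
\end{itemize}
At each stage we replace the current gas by true waves, at the price of a new and much smaller gas. The scheme is in the spirit of convex integration \cite{DS}. Dividing an error by the solution, in order to put it into a coefficient, is the device used in the counterexamples of Pli\'s and Cohen to uniqueness in the Cauchy problem (see \cite{Ho}). Finite time extinction caused by a prescribed singular \emph{linear} damping is known from \cite{CC,FHS}.

Section~\ref{sec:setting} introduces a relaxed form of \eqref{eq:main}. Section~\ref{sec:relaxed} contains the operations that we perform on its solutions. In section~\ref{sec:pde} we construct a first relaxed solution and prove the main result. Section~\ref{sec:open} lists what remains open.

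\section{Functional setting}\label{sec:setting}

\begin{defn}
A \emph{finite energy solution} of \eqref{eq:main} is a distributional solution
\[u\in C^0([0,\infty),H^1_0(\Omega))\cap C^1([0,\infty),L^2(\Omega))\quad\text{with}\quad u_t\in L^4((0,\infty)\times\Omega).\]
\end{defn}
This is the class in which the problem is well posed \cite{LS}.

From now on $x\in\re^3$, and we set $\Box=\partial_t^2-\Delta$, $g_{(j)}=\partial_t^jg$ and $\psi=t+|x|$. We write $v=u_t$, $\tilde v=\tilde u_t$, and so on. We work in a strip $t_*<t<3$, where $-1\le t_*<0$, with functions supported in a fixed ball. We put
\[\|g\|_{\mathcal E}=\sup_t\|\nabla_{t,x}g\|_{L^2},\qquad [g]_A=\max_{j\le5}\sup_A|g_{(j)}|,\]
and we omit $A$ when it is the whole strip. \emph{Each statement is understood after increasing $t_*$ by an arbitrarily small amount.} These amounts are chosen so that $t_*$ stays negative until the end.

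A smooth function $H\ge0$ is \emph{tame} if each of its derivatives is locally $O(H^{1-\gamma})$ for every $\gamma>0$. The usual cut-offs built from $e^{-1/s}$ are tame. The class is stable under sums, products, square roots and composition with smooth maps.

\begin{defn}
A \emph{gas} is a tame function $F(t,x,\omega)$, with $\omega\in S^2$, of bounded support. Its \emph{density} is $\int F\,d\omega$. Given a solution of $\Box u+v^3+3bv=0$ near the support of $F$, we say that $F$ \emph{has margin} $\mu$ if
\begin{equation}\label{eq:gas}
(\partial_t+\omega\cdot\nabla)F+(3v^2+3b+\mu)F\le0 .
\end{equation}
\end{defn}

Fix a finite set of points, called \emph{tips}, and let $d(x)$ be the minimum of $1$ and the distance from $x$ to this set. We denote by $\Sy^m$ the class of functions, possibly depending also on a phase $\theta\in\re/2\pi\mathbb Z$, that are smooth off the tips and satisfy $|\partial_t^j\partial_\theta^l\partial_x^\alpha g|\le C_{jl\alpha}d^{\,m-|\alpha|}$.

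A \emph{packet} with tip $y_k$ is a function $W_k(t,x,\theta_k)$ with mean zero in $\theta_k$, supported in
\[\K_k=\{(t,y_k+r_k\omega):\ \omega\in\Gamma_k,\ t+r_k\in J_k\},\]
where $\Gamma_k\subseteq S^2$ and $J_k\subseteq\re$ are compact. It stands for a wave with phase $t+r_k$ and infinite frequency. Different packets have different tips. We set $L_k=\partial_t-\partial_{r_k}$ and $\LL_kW=r_k^{-1}L_k(r_kW)$, and the \emph{rays} of $\K_k$ are the integral lines of $L_k$. The \emph{relaxed system} is
\begin{equation}\label{eq:relaxed}
\begin{aligned}
\Box u+\av{S^3}+3bv&=f_0,\\
2\LL_kW_k+\av{S^3}_k-\av{S^3}+3bW_k&=0,
\end{aligned}\qquad\qquad S=v+\sum_kW_k .
\end{equation}
Here $\av\cdot$ is the mean over all phases, and $\av\cdot_k$ is the mean over all phases except $\theta_k$. The coefficient $b$ is \emph{prescribed}. We make the following assumptions, where $\kappa\ge3$ is an absolute constant to be fixed after Lemma~\ref{lem:stab}.
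\begin{itemize}
\item[(A1)] $b\ge0$ and $b\in\Sy^{-1}$.
\item[(A2)] The cone $\{y_k+r\omega:r>0,\ \omega\in\Gamma_k\}$ contains no tip.
\item[(A3)] On $\K_k$ the derivatives $b_{(j)}$ with $j\ge1$ are bounded, and $b\ge\kappa/r_k$ when $r_k$ is small.
\end{itemize}

\begin{defn}
A solution of \eqref{eq:relaxed} is \emph{regular} if $u\in\Sy^0$, all $u_{(j)}$ are bounded in $H^1$, and $W_k\in\Sy^\kappa$. An \emph{approximate solution} has the same properties, except that only $W_k\in\Sy^0$ is required, and it satisfies \eqref{eq:relaxed} up to errors $f$ and $f_k$. These are such that $f$ is smooth off the tips, all $f_{(j)}$ are bounded in $L^2$, and $f_k\in\Sy^0$ is supported in $\K_k$.
\end{defn}

\begin{rmk}\label{rmk:local}
The sets $\{\psi<\tau\}$ are backward light cones. By the energy estimate on cones, the solution in such a set does not depend on what happens outside. When only this set matters, we cut off $u$ and $b$ outside it, in a region where they are smooth and there are no packets. This is the only origin of the smooth term $f_0$, which is left unchanged by all the operations below.
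\end{rmk}

\section{Results for the relaxed system}\label{sec:relaxed}

\subsection{Stability}

Let $\vartheta(t)\in[0,1]$ be a smooth function that vanishes near $t_*$ and equals one after a slightly later time. We always remove the errors $\vartheta f$ and $\vartheta f_k$ instead of $f$ and $f_k$. Thus corrections vanish near $t_*$, and no compatibility condition arises.

\begin{lemma}[Stability]\label{lem:stab}
There is an absolute constant $p$ with the following property. Consider an approximate solution, and numbers $M\ge2$, $h\in(0,1]$, $\delta>0$. Assume that there are at most $M$ packets, that each $\K_k$ has distance at least $1/M$ from the other tips, and that $b\ge1/r_k$ on $\K_k\cap\{r_k\le h\}$. Assume also that, for $0\le j\le9$ and all $w\in H^1$ supported in the fixed ball,
\begin{gather*}
h^j|v_{(j)}|+h^j|W_{k(j)}|\le M,\qquad\|b_{(j)}w\|_{L^2}\le M\|\nabla w\|_{L^2},\qquad|b_{(j+1)}|\le M\ \text{ on }\K_k,\\
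\|(\vartheta f)_{(j)}\|_{L^\infty L^2}+\|(\vartheta f_k)_{(j)}\|_{L^\infty}\le\delta .
\end{gather*}
If $\delta':=h^{-p}\exp(M^p)\,\delta\le1$, then there is a regular solution with
\[\|\tilde u-u\|_{\mathcal E}+[\tilde u-u]+\max_k\|\tilde W_k-W_k\|_{L^\infty}\le\delta'.\]
\end{lemma}

\begin{proof}
The differences $z=\tilde u-u$ and $w_k=\tilde W_k-W_k$ must solve
\[\Box z+3bz_t=-\mathcal N-\vartheta f,\qquad2\LL_kw_k+3bw_k=-\mathcal N_k-\vartheta f_k .\]
Here $\mathcal N$ and $\mathcal N_k$ are sums of phase averages of cubic monomials, each containing a factor $z_t$ or $w_l$, and $\mathcal N_k$ is supported in $\K_k$.

\step{Estimates}
Put $D=h\partial_t$, and suppose that $|D^jz_t|+|D^jw_k|\le1$ for $j\le4$. For $j\le9$ we apply $D^j$ to the equations, and we multiply them by $D^jz_t$ and $D^jw_k$. The terms in which $b$ is not differentiated have the good sign. For $i\ge1$ we have $\|D^ib\,D^{j-i}z_t\|_{L^2}\le M\|\nabla D^{j-i+1}z\|_{L^2}$, and $|D^ib|\le M$ on $\K_k$. In each monomial at most one factor carries more than four derivatives. Hence Gronwall's lemma gives
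\[\|D^jz\|_{\mathcal E}+\|D^jw_k\|_{L^\infty L^2}\le\exp(M^C)\,\delta,\qquad j\le9 .\]
The first equation now bounds $\Delta z_{(j)}$ in $L^2$ for $j\le5$, and therefore it bounds $[z]$, with the loss of a power of $h$.

Let $\varpi_k=\max\{r_k,h\}$. If $2\LL_kw+3bw=g$, then $L_k(\varpi_k|w|)\le\varpi_k|g|$. Moreover $\varpi_l\ge1/M$ on $\K_k$ when $l\ne k$. So Gronwall's lemma applies to $\max_k\sup\varpi_k|D^jw_k|$ for $j\le4$. This improves the initial supposition if $p$ is large.

Picard iteration in the same norms gives local existence, and the estimates make the solution global. The energy estimate of order $j$ needs pointwise bounds only up to order $j/2$. By induction, all time derivatives of $z$ and $w_k$ are bounded.

\step{Regularity}
Away from the tips, the transport equations give $\tilde W_k$ as many space derivatives as $\tilde v$ has along the rays, which by (A2) stay away from the other tips. The first equation, read as an elliptic equation with $\tilde u_{tt}$ on the right, gains derivatives. By induction the solution is smooth off the tips.

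Near a tip we repeat the induction on dyadic shells, with rescaled interior estimates. We use the following consequence of (A3), valid for $m\le\kappa$ along the rays that start at a distance from $y_k$ which is bounded below:
\begin{equation}\label{eq:decay}
2\LL_kw+3bw=O(r_k^{m-1})+O(\sup\nolimits_\theta|w|)\quad\Longrightarrow\quad w=O(r_k^m).
\end{equation}
After increasing $t_*$ all rays are of this kind. Applying \eqref{eq:decay} to $\tilde W_k$, and to its derivatives with respect to $t$, $\theta$, $r_k\partial_{r_k}$ and $\omega$, we find $\tilde W_k\in\Sy^\kappa$ and $\tilde u\in\Sy^0$.
\end{proof}

We now fix $\kappa:=p+12$.

\begin{rmk}\label{rmk:stab}
The same proof gives three further facts.

(a) A solution can be continued as long as the time derivatives of order at most four of $v$ and $W_k$ stay bounded. For this the profiles need only be bounded in $\theta$, and bounded linear terms may be added to the transport equations.

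(b) The system linearized at a regular solution can be solved without any smallness of the sources. If the sources of the transport equations are in $\Sy^{m-1}$, with $1\le m\le\kappa$, then the profiles are in $\Sy^m$.

(c) The solution of $\Box z+3bz_t=\vartheta f$ satisfies $\|z_{(j)}\|_{\mathcal E}\le e^{CM}\sum_{i\le j+1}\|(\vartheta f)_{(i)}\|_{L^\infty H^{-1}}$ when $M$ bounds $b_{(i)}$ as in the lemma for $i\le j$. It suffices to integrate the source term by parts in time.
\end{rmk}

\subsection{Absorbers}

The next lemma produces the singular damping required by (A3). Its point is that a narrow cone can be damped strongly by a gas that crosses it, while the gas damps itself only weakly.

\begin{lemma}[Absorbers]\label{lem:abs}
There are absolute constants $\eta>0$ and $C$ with the following property. Let $\mathcal C$ be a circular cone with vertex $y$ and aperture $\eta$, let $r=|x-y|$, and let $\mathcal Y$ be a finite set not containing $y$. Let $\zeta:\re\to[0,1]$ be tame, with support bounded above. Then there is $\delta_0>0$ such that, for every $\lambda\ge1$ and every small enough $r_0$, there is a function $F\ge0$ whose density $b\in\Sy^{-1}$ has the following properties.
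\begin{enumerate}
\item[\rm(1)] With $b^*=Ce^{4\lambda r}r^{-1}\min\{1,r_0/r\}^{1/2}$, we have $b\le b^*$ and $b_{(j)}^2\le C_j\,b\,b^*$, where $C_j$ depends only on $\zeta$.
\item[\rm(2)] The support of $F$ has distance at least $\delta_0$ from $\mathcal Y$, and on it $t+r$ is within $Cr_0$ of $\operatorname{supp}\zeta$.
\item[\rm(3)] On the part of $\mathcal C$ where $t+r$ is farther than $Cr_0$ from $\{\zeta\ne1\}$, the function $b$ is independent of $t$, vanishes for $r\ge Cr_0$, and is at least $\kappa/r$ for $r\le r_0/2$.
\item[\rm(4)] $(\partial_t+\omega\cdot\nabla)F+(\lambda+3b+6r^{-1}\mathbf 1_{\mathcal C})F\le0$.
\item[\rm(5)] $F$ is the increasing limit of gases that satisfy {\rm(1), (2)} and {\rm(4)}. Their densities converge to $b$ in $L^\infty L^2$, together with all time derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=0$ and $\mathcal C=\{x_1^2+x_2^2\le\eta^2x_3^2,\ x_3\ge0\}$. We use the directions $\omega$ parallel to $(1,\xi)$, with $\xi$ in the unit disc. The quantities $(X_2,X_3)=(x_2,x_3)-x_1\xi$ and $t-x\cdot\omega$ are constant along rays.

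Let $\Phi(\xi)\in[0,1]$ be tame, supported in the open disc, equal to one on half of it, and zero near the directions of the lines joining $0$ to $\mathcal Y$. Let $\chi$ be equal to one on $[-1,1]$ and supported in $[-2,2]$, with $\chi$ and $1-\chi$ tame. Let $G_0$ be tame and nonincreasing, equal to $1$ for $s\le2$ and to $0$ for $s\ge3$, and put $G(s)=(4-s)^{1/2}G_0(s)$. We define $F=0$ for $X_3\le0$, and otherwise
\[F=\frac{K}{X_3}\,\Phi(\xi)\,\chi\Big(\frac{X_2}{4\eta X_3}\Big)\chi\Big(\frac{X_3}{r_0}\Big)G\Big(\frac{x_1}{\eta X_3}\Big)e^{-4\lambda x_1}\zeta(t-x\cdot\omega).\]
Property (2) is clear. On $\mathcal C$ the quantity $X_3$ is comparable with $r$, and (3) follows if $K$ is a large multiple of $\kappa$, independent of $\eta$.

If $|x_1|\le r/10$, then $X_3$ is comparable with $r$ on the support. Moreover $G\le C\eta^{-1/2}$, and the relevant $\xi$ form a set of measure at most $C\eta r/(|x_1|+\eta r)$. If $|x_1|\ge r/20$, we integrate in the variables $(X_2,X_3)$, using $d\xi=x_1^{-2}dX_2\,dX_3$. In both cases we obtain, with $C$ independent of $\eta$,
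\begin{equation}\label{eq:babs}
b\le CK\eta^{1/2}e^{4\lambda r}\,\frac{\min\{1,r_0/r\}^{1/2}}{|x_1|+\eta r}.
\end{equation}
The same two formulas can be differentiated in $x$, and they give $b\in\Sy^{-1}$. Since $|\zeta^{(j)}|^2\le C_j\zeta$, we obtain (1).

We have $-G'\ge G/(8+8|s|)$ and $X_3\le2r$. Hence
\[-(\partial_t+\omega\cdot\nabla)F\ge\Big(2\lambda+\frac1{24(|x_1|+\eta r)}\Big)F.\]
On $\mathcal C$ we have $1/r\le2\eta/(|x_1|+\eta r)$. Now (4) follows from \eqref{eq:babs} if $\eta$ is small: for $r\le1/\lambda$ we use the second term in parentheses, and for $r\ge1/\lambda$ we have $3b\le\lambda$ when $r_0$ is small. For (5) we multiply $F$ by $1-\chi(X_3/r_1)$ and let $r_1\to0$.
\end{proof}

\begin{rmk}\label{rmk:trunc}
Once no packet is left, the absorbers can be replaced by the gases in (5). Indeed Lemma~\ref{lem:stab} applies with $M$ and $h$ independent of $r_1$, by Hardy's inequality. The new solution is as close to the old one as we wish, and it is smooth by elliptic regularity.
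\end{rmk}

\subsection{From packets to waves}

\begin{prop}[Realization of a packet]\label{prop:wkb}
Let $(u,W_0,\dots,W_n)$ be a regular solution. For small $\ep>0$ there is a regular solution $(u^\ep,W_1^\ep,\dots,W_n^\ep)$, with the same $b$ and $f_0$, such that the following hold as $\ep\to0$.
\begin{enumerate}
\item[\rm(1)] $W_k^\ep\to W_k$ uniformly, $|v^\ep-v|\le\sup_\theta|W_0|+o(1)$, and $[u^\ep-u]_A\to0$, where $A$ is the complement of $\K_0$.
\item[\rm(2)] At $t=0$ the function $\nabla_{t,x}(u^\ep-u)$ tends weakly to zero in $L^2$, and the square of its norm tends to $2\int\av{W_0^2}\,dx$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi=t+r_0$, where here $r_0=|x-y_0|$, and let $\theta$ stand for $\phi/\ep$. We look for a solution of the form
\[\bar u(t,x)+\ep\,\Theta(t,x,\theta),\qquad V_k(t,x,\theta,\theta_k)\quad(k\ge1),\]
where $\Theta$ has mean zero. Put $V_0=\partial_\theta\Theta$ and $S=\bar u_t+\ep\Theta_t+\sum_{k\ge0}V_k$. Let $\av\cdot$ and $\av\cdot_0$ denote the means over all phases, and over all phases except $\theta$. Let $\av\cdot_{0k}$ denote the mean that keeps both $\theta$ and $\theta_k$. It suffices to solve
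\begin{gather*}
\Box\bar u+\av{S^3}+3b\bar u_t=f_0,\\
2\LL_0V_0+\av{S^3}_0-\av{S^3}+3bV_0=-\ep(\Box\Theta+3b\Theta_t),\\
2\ep^{-1}(L_k\phi)\,\partial_\theta V_k+2\LL_kV_k+\av{S^3}_{0k}-\av{S^3}_0+3bV_k=0 .
\end{gather*}
We expand in powers of $\ep$, starting from $(\bar u,V_k)=(u,W_k)$.

By (A2), the compact set $\K_0\cap\K_k$ contains no tip, and the rays of the two packets are never parallel on it. Thus $L_k\phi>0$ there. The part of the last equation of order $\ep^{i-1}$ that has mean zero in $\theta$ therefore determines the oscillating part of the $i$-th coefficient of $V_k$. This part is smooth and supported in $\K_0\cap\K_k$.

The remaining unknowns of order $i$ solve the linearization of \eqref{eq:relaxed} at $(u,W_k)$, with sources that are already known. If the profiles of order $i-1$ are in $\Sy^{\kappa-i+1}$, then the sources of the transport equations are in $\Sy^{\kappa-i-1}$. By Remark~\ref{rmk:stab}(b), the profiles of order $i$ are in $\Sy^{\kappa-i}$.

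We stop at order $p+10=\kappa-2$. We obtain an approximate solution whose errors, together with nine time derivatives, are $O(\ep^{p+1})$. Lemma~\ref{lem:stab} applies with $h=\ep$ and $M$ independent of $\ep$, and it corrects this solution by $O(\ep)$. Statements (1) and (2) can be read off the leading term, because $|\nabla_{t,x}\phi|^2=2$.
\end{proof}

\subsection{From a gas to waves}

This is the central step. A gas is replaced by true waves and by a new gas, which is as small as we wish.

\begin{prop}[Removal of a gas]\label{prop:gas}
Let $\tau<\tau'<3$, and let $u$ be a smooth solution of $\Box u+v^3+3(b+b')v=f_0$. Assume that $b$ is the density of a gas with margin $1$ supported in $\{\psi\le\tau\}$, and that $b'\ge0$ and $f_0$ are smooth and vanish in $\{\psi\le\tau'\}$. Let $\varphi\in L^2$ and $\ep>0$.

Then there is a smooth solution of $\Box u^*+(v^*)^3+3(b^*+b')v^*=f_0$, where $b^*$ is the density of a gas with margin $2$ supported in $\{\psi<\tau'\}$, such that
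\begin{gather*}
\|b^*\|_{L^\infty L^2}+[u^*-u]_{\{\psi\ge\tau'\}}+\Big|\int(v^*-v)(0)\,\varphi\,dx\Big|\le\ep,\\
\|\nabla_{t,x}(u^*-u)(0)\|_{L^2}^2\le2\int b(0,x)\,dx+\ep .
\end{gather*}
\end{prop}

\begin{proof}
We replace the gas by a large number of packets with square wave profiles, depending on a small parameter $s$. The constants $C$ do not depend on $s$.

\step{The packets}
Let $V=3v^2+3b$ and $\beta=-(\partial_t+\omega\cdot\nabla+V)F$. Then $\beta\ge F$, and hence $\beta$ is tame. Integrating along rays, and writing $x=y+r\omega$, we find
\begin{equation}\label{eq:rep}
b(t,x)=\int\beta(t+r,y,-\omega)\exp\Big(\int_0^rV(t+\sigma,x-\sigma\omega)\,d\sigma\Big)\frac{dy}{r^2}.
\end{equation}

Take a finite tame partition of unity on $S^2$, subordinate to caps of aperture $\eta$. With each of its elements we associate a translate of the lattice $Rs\mathbb Z^3$. Here $R$ is fixed, and the translates are chosen so that all points are at mutual distance at least $2s$. The tips $y_k$ are the points that lie in the ball $|y|\le4$. We put $\rho=(Rs)^3$.

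Let $\chi_k(\omega)$ be the element of the partition associated with $y_k$, multiplied by a tame cut-off. This cut-off removes the half-lines from $y_k$ that pass within $s^{7/4}$ of another tip, and it equals one on those that do not pass within $2s^{7/4}$. The directions concerned have measure at most $C\sum_{l\ne k}s^{7/2}|y_l-y_k|^{-2}\le Cs^{1/2}$. We set $\Gamma_k=\operatorname{supp}\chi_k$ and $J_k=[-1,\tau-|y_k|]$, so that (A2) holds. We also set
\[\beta_k=\beta(t+r_k,y_k,-\omega),\qquad Z_k=\rho\,\chi_k\,\beta_k\exp\Big(\int_0^{r_k}V(t+\sigma,x-\sigma\omega)\,d\sigma\Big).\]
Then $L_k\beta_k=0$ and $L_kZ_k=-VZ_k$, and $\sum Z_k/r_k^2$ is a Riemann sum for \eqref{eq:rep}.

We use the weights
\[Y_k^*=\min\Big\{\frac1{r_k},\frac\rho{r_k^2}\Big\},\qquad Y_k^\sharp=\min\Big\{\frac{\rho^{1/4}}{r_k^{5/4}},\frac\rho{r_k^2}\Big\},\qquad\Sigma_k=1+\sum_{l\ne k}Y_l^*,\]
and we denote by $T_kg(t,x)$ the integral of $g$ along the part of the ray of $\K_k$ that precedes $(t,x)$. On the fixed ball, for $\nu\ge1$,
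\begin{equation}\label{eq:geom}
\Big\|\sum Y_k^\sharp\Big\|_{L^2}\le C,\qquad\sum_{r_k\ge s}\frac\rho{r_k^2}\le C,\qquad e^{-\nu t}\,T_k(e^{\nu t}\Sigma_k)\le C\Big(\frac1\nu+s^{1/4}\Big)\quad\text{on }\K_k .
\end{equation}
For the last inequality, note that at most $C/s$ tips are within distance $s$ of a ray, and each of them contributes at most $C\rho s^{-7/4}$.

To each tip we attach an absorber with density $b_k$, given by Lemma~\ref{lem:abs}. We take as $\mathcal Y$ the set of the other tips. We take $\zeta=\zeta_0(\cdot+|y_k|)$, where $\zeta_0$ equals one on a neighborhood of $(-\infty,\tau]$ and is supported in $(-\infty,\tau')$. The number $\lambda=\lambda(s)$ is chosen at the end of the proof, and it does not depend on $r_0$. We take $r_0$ so small that $b_k\le CY_k^*$ and $b_{k(j)}^2\le Cb_kY_k^*$, and that $|b_{k(j)}|\le s^4$ for $r_k\ge\min\{s^{7/4},\delta_0\}$ and $j\le9$. In particular $\|\sum b_k\|_{L^\infty L^2}$ is as small as we wish.

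\step{An approximate solution}
When $W_k=Y_k^{1/2}\operatorname{sign}\sin\theta_k$, system \eqref{eq:relaxed} becomes
\begin{equation}\label{eq:square}
\Box u+v^3+3(B+b')v=f_0,\qquad L_k\log(r_k^2Y_k)=-(3v^2+3B-2Y_k),
\end{equation}
where $B=\sum(Y_l+b_l)$. On $\K_k$ we define
\[E_k=\exp\Big(-3\int_{r_k}^\infty b_k\,dr\Big),\qquad R_k=\int_{r_k}^\infty\frac{E_k}{r^2}\,dr,\qquad\bar Y_k=\frac{E_kZ_k}{r_k^2(1+Z_kR_k)} .\]
The first two functions do not depend on $t$. Since $E_k/r_k\le R_k\le1/r_k$, we have $\bar Y_k\le C\min\{1/r_k,\rho\beta_k/r_k^2\}$. A direct computation shows that $(u,\bar Y_k)$ satisfies \eqref{eq:square} with the additional right-hand sides
\[f=3(\bar B-b)v,\qquad e_k=3(\bar B-\bar Y_k-b_k-b)+\frac{VZ_kR_k}{1+Z_kR_k}.\]

The sum of the $\bar Y_l$ with $r_l\ge s$ is bounded. It converges to $b$ in $L^1$, uniformly in $t$, by \eqref{eq:rep} and because few directions were removed. The sum of the $\bar Y_l$ with $r_l<s$ tends to zero in $L^{4/3}$, and its restriction to the shells $s^{7/4}\le r_l<s$ tends to zero in $L^2$. Finally $Z_kR_k\le C\rho/r_k$. Therefore
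\begin{equation}\label{eq:cons}
f\to0\ \text{ in }L^{4/3},\qquad e^*:=\max_k|e_k|\mathbf 1_{\K_k}\to0\ \text{ in }L^2 .
\end{equation}
By tameness, for $i\le9$ and every $\gamma>0$,
\[|\bar Y_{k(i)}|\le C\beta_k^{-\gamma}\bar Y_k,\qquad\beta_k^{-1/4}\bar Y_k\le CY_k^\sharp,\qquad T_k|e_{k(i)}|\le C.\]

Let $(\tilde u,Y_k)$ solve \eqref{eq:square} with the additional right-hand sides $(1-\vartheta)f$ and $(1-\vartheta)e_k$, and coincide with $(u,\bar Y_k)$ near $t_*$. We work on the maximal interval where $|\tilde v_{(i)}-v_{(i)}|\le1$ for $i\le4$, and we show that this bound improves to $o(1)$ as $s\to0$.

The function $\ell_k=\log(\bar Y_k/Y_k)$ solves
\begin{equation}\label{eq:ell}
L_k\ell_k+\bar Y_k(1-e^{-\ell_k})=Q_k:=3(\tilde v^2-v^2)+3\sum_{l\ne k}(Y_l-\bar Y_l)+\vartheta e_k .
\end{equation}
Since $Q_k\ge-C\Sigma_k$, estimate \eqref{eq:geom} gives $\ell_k\ge-C$. Then $Q_k\le C\Sigma_k$, and hence $|\ell_k|\le C$.

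\step{Convergence in energy}
Let $A_k=Y_k^{1/2}$, $\bar A_k=\bar Y_k^{1/2}$, and $\mathcal D^2=(\tilde v-v)^2+\sum(A_k-\bar A_k)^2$. We use the form \eqref{eq:relaxed} of the equations, together with $(a^3-c^3)(a-c)\ge(a-c)^4/4$ and Jensen's inequality in the phases. We obtain
\[\frac d{dt}\int\Big(\frac12|\nabla_{t,x}(\tilde u-u)|^2+\sum(A_k-\bar A_k)^2\Big)+\frac14\int\mathcal D^4\le\int\Big(|f|+Ce^*\Big(\sum Y_k^*\Big)^{1/2}\Big)\mathcal D .\]
By \eqref{eq:geom} and \eqref{eq:cons}, the factor in parentheses on the right tends to zero in $L^{4/3}$. Thus
\begin{equation}\label{eq:L2}
\|\tilde u-u\|_{\mathcal E}\to0,\qquad\sum\int Y_k(0,x)\,dx\to\int b(0,x)\,dx ,
\end{equation}
the second statement being valid once the interval contains $t=0$.

\step{Time derivatives of the packets}
We differentiate \eqref{eq:ell} $i$ times, with $1\le i\le9$. Then $(L_k+Y_k)\ell_{k(i)}-Q_{k(i)}$ equals $Y_k$ times a polynomial in lower derivatives of $\ell_k$, with coefficients that are $O(\beta_k^{-\gamma})$. Along a ray $\beta_k$ is constant and $\int Y_ke^{-\int Y_k}\le1$. By induction,
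\begin{equation}\label{eq:Yi}
|Y_{k(i)}|\le CY_k\,\beta_k^{-1/8}\,\mathcal P_{k,i},
\end{equation}
where $\mathcal P_{k,i}$ is the sum of $1$ and of all products of factors $T_k|Q_{k(a)}|$, with $a\ge1$, of total order at most $i$.

Let $i\le4$, and suppose that $T_k|Q_{k(a)}|\le C$ for $a<i$. On $\K_k$ we have $|Y_{l(i)}|\le CY_l^*(1+T_l|Q_{l(i)}|)$ for $l\ne k$. By \eqref{eq:geom}, the number $m=\max_k\sup e^{-\nu t}T_k|Q_{k(i)}|$ satisfies $m\le C+C(\nu^{-1}+s^{1/4})m$. So it is bounded, and
\begin{equation}\label{eq:low}
Y_{k(i)}^2/Y_k+|Y_{k(i)}|\le CY_k^\sharp,\qquad i\le4 .
\end{equation}

For the higher orders we put $G_1=\sum_k\sum_{a\le9}Y_{k(a)}^2/Y_k$ and $G=G_1+\sum_{a\le9}\tilde v_{(a)}^2$. On $\K_k$ we have $|Q_{k(a)}|\le C(\Sigma_kG)^{1/2}$, up to terms with bounded ray integrals. A product in \eqref{eq:Yi} has at most one factor of order greater than four. Hence
\[G_1\le C\sum_kY_k^\sharp\Big(1+\big(T_k\sqrt{\Sigma_kG}\big)^2\Big).\]
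We split each ray at $r_k=s$ and apply the Cauchy--Schwarz inequality.
\begin{itemize}
\item The outer part contributes at most $C(\nu^{-1}+s^{1/4})\int e^{-2\nu t}G\,dr$ to $e^{-2\nu t}(T_k\sqrt{\Sigma_kG})^2$. We multiply by $Y_k^\sharp$, integrate, and sum, using $\int Y_k^\sharp r^2dr\le C\rho$ and the second bound in \eqref{eq:geom}.
\item On the inner part $\Sigma_k\le C$, so that the contribution is at most $Cr_k^{-1}\int_0^se^{-2\nu t}G\,r^2dr$. Here we use that $\int_0^sY_k^\sharp\,r\,dr\to0$ and that the balls $\{r_k<s\}$ are disjoint.
\end{itemize}
The result is
\begin{equation}\label{eq:high}
\iint e^{-2\nu t}G_1\le C+\big(C\nu^{-1}+o(1)\big)\iint e^{-2\nu t}G .
\end{equation}

\step{Time derivatives of the mean field}
In the energy identity for $\tilde u_{(j)}$, with $j\le9$, the term $3\int B\tilde v_{(j)}^2$ has the good sign. For $a\ge1$ and any $\gamma>0$ we write
\[|B_{(a)}\tilde v_{(j-a)}\tilde v_{(j)}|\le\gamma B\tilde v_{(j)}^2+C_\gamma\frac{B_{(a)}^2}B\,\tilde v_{(j-a)}^2 .\]
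If $a\le4$, then $B_{(a)}^2/B$ is bounded in $L^{3/2}$ by \eqref{eq:low}, and $\|\tilde v_{(j-a)}\|_{L^6}\le C\|\nabla\tilde u_{(j-a+1)}\|_{L^2}$. If $a\ge5$, then $\tilde v_{(j-a)}$ is bounded and $B_{(a)}^2/B\le G_1+C\sum Y_k^*$. The cubic term, the term with $b'$ and the sources are estimated as in Lemma~\ref{lem:stab}. Taking $\nu$ large and using \eqref{eq:high}, we find that $G$ and $|\nabla\tilde u_{(j)}|^2$, for $j\le9$, have bounded space-time integrals.

We now use the identity $\Delta\tilde v=\partial_t(\tilde v_t+\tilde v^3+3(B+b')\tilde v-f_0-(1-\vartheta)f)$. By \eqref{eq:low}, the right-hand side is bounded in $L^2_xH^3_t$. It is also bounded in $L^{4/3}_xH^7_t$. Indeed, for $a\le4$ we have $B_{(a)}\in L^2_xL^\infty_t$ and $\tilde v_{(8-a)}\in L^6_xL^2_t$, while for $a\ge5$ we have $|B_{(a)}|\le C(\sum Y_k^*)^{1/2}(G+\sum Y_k^*)^{1/2}$.

By interpolation in $t$ and H\"older's inequality, $\Delta\tilde v$ is bounded in $L^{8/5}_xH^5_t$. Since $8/5>3/2$, the function $\tilde v$ is bounded and H\"older continuous in $x$, uniformly in $s$, with values in $H^5_t$. Interpolating with \eqref{eq:L2} we conclude that $[\tilde u-u]\to0$. By Remark~\ref{rmk:stab}(a), for small $s$ the solution exists in the whole strip.

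We fix such an $s$. After the time when $\vartheta$ becomes equal to one, \eqref{eq:square} gives $L_k(r_k^2Y_k)^{-1}\ge r_k^{-2}$. Increasing $t_*$ beyond that time by an amount $\delta_1$, fixed in advance, we obtain
\begin{equation}\label{eq:sat}
Y_k\le r_k^{-1}+\delta_1^{-1}.
\end{equation}

\step{Smoothing of the profiles}
For $\xi\in[-1,1]$ let $w_k(t,x,\xi)$ be the solution of
\[2\LL_kw+w^3+3\tilde v(w^2-Y_k)+3(\tilde v^2+B-Y_k)w=0\]
with initial value $\xi A_k$. Since $\pm A_k$ are solutions, we have $|w_k|\le A_k$. The regularity argument of Lemma~\ref{lem:stab} gives $w_k\in\Sy^\kappa$, uniformly in $\xi$.

Let $\Pi(\theta)\in[-1,1]$ be smooth, and equal to $+1$ and to $-1$ on two sets of relative measure $(1-\gamma)/2$. The functions $w_k(t,x,\Pi(\theta_k))$, minus their means, form with $\tilde u$ an approximate solution. Its errors are $O(\gamma)$, and the other bounds in Lemma~\ref{lem:stab} are independent of $\gamma$. As $\gamma\to0$ we obtain regular solutions with $|W_k|\le A_k+o(1)$ and $\av{W_k^2}=Y_k+o(1)$, whose mean field is arbitrarily close to $\tilde u$.

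\step{Conclusion}
We apply Proposition~\ref{prop:wkb} to the packets one after the other, and then Remark~\ref{rmk:trunc}. This defines $u^*$ and $b^*$. Each new wave is almost orthogonal to the sum of the previous ones, so that the stated estimates follow from \eqref{eq:L2}.

It remains to check the margin. We can arrange that $|v^*|\le|v|+1+\sum A_l$. On the support of the $k$-th absorber, whose cone we call $\mathcal C_k$, estimate \eqref{eq:sat} and property (2) of Lemma~\ref{lem:abs} give
\[3(v^*)^2+3\sum_{l\ne k}b_l+2\le6r_k^{-1}\mathbf 1_{\mathcal C_k}+\lambda_0,\]
where $\lambda_0$ depends only on $v$, on the tips, and on $\delta_0$ and $\delta_1$. With $\lambda=\lambda_0$, property (4) gives margin $2$.
\end{proof}

\subsection{Barriers}

\begin{lemma}[Barriers]\label{lem:barrier}
Let $u$ and $\tilde u$ be smooth solutions of $\Box u+v^3+3bv=0$ in a band $A=\{|\psi-\sigma|\le\delta/4\}$. Assume that $b$ is the density of a gas, and that $b$ and $|v|$ are bounded away from zero in $A$. Let $\chi$ be smooth, equal to $1$ for $\psi\le\sigma-\delta/8$ and to $0$ for $\psi\ge\sigma+\delta/8$.

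If $[\tilde u-u]_A$ is small enough, then $u'=u+\chi(\tilde u-u)$ solves the same equation with a coefficient $b'$, which differs from $b$ only where $|\psi-\sigma|\le\delta/8$. This coefficient is the density of a gas, whose margin tends to the original one as $[\tilde u-u]_A\to0$.
\end{lemma}

\begin{proof}
The difference $z=\tilde u-u$ solves $\Delta z=z_{tt}+(\tilde v^2+\tilde vv+v^2+3b)z_t$. By interior elliptic estimates, $z$ is $O([z]_A)$ in $C^2$ where $|\psi-\sigma|\le\delta/8$. The function $f=\Box u'+(v')^3+3bv'$ is supported there, and it is $O([z]_A)$ in $C^1$. We set
\begin{equation}\label{eq:barrier}
b'=b-\frac f{3v'},\qquad F'=\frac{b'}b\,F .
\end{equation}
Then $b'/b$ is close to $1$ in $C^1$, and the conclusion follows from \eqref{eq:gas}.
\end{proof}

\section{Finite time extinction}\label{sec:pde}

\subsection{A first relaxed solution}

We need a relaxed solution, supported in a backward cone, with infinitely many barriers. Its velocity must not vanish on the barriers, and yet it must disappear in finite time. We obtain this from packets whose profile has a nonzero third moment, because these packets act as sources in \eqref{eq:relaxed}.

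Let $n_0$ be large. For $n\ge n_0$ we put $\delta_n=n^{-2}/100$, $\tau_{n_0}=1$, $\tau_{n+1}=\tau_n+100\delta_n$, and $T_0=\lim\tau_n<2$. We write $I_n(a,c)$ for the set $\{a\delta_n\le\psi-\tau_n\le c\delta_n\}$.

\begin{prop}\label{prop:base}
There is a solution of \eqref{eq:relaxed} in $\{t>-1/2,\ \psi<T_0\}$, with $f_0=0$ and regular in every smaller cone, which has the following structure in each slab $I_n(0,100)$.
\begin{enumerate}
\item[\rm(1)] There are two gases with margin $2$ and density at most $Ce^{-n}$, supported in $I_n(10,30)$ and $I_n(40,60)$. Each of these layers contains a band as in Lemma~\ref{lem:barrier}.
\item[\rm(2)] There is one packet, with tip $0$ and $|W|\le e^{-n}$. There is also its absorber, with $\lambda=10$ and density at most $e^{-n}$ in $L^\infty L^2$. Both are supported in $I_n(75,85)$.
\item[\rm(3)] The supremum of $|v|$ on the slab, and the $H^1$ norm of $u$ on its time sections, are at most $e^{-n}$.
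\end{enumerate}
There are no other packets and no other contributions to $b$.
\end{prop}

\begin{proof}
Let $q$ be a large absolute constant, and let
\[h_n=\exp\big(-(1+1/(24q))^n\big),\qquad\ep_n=h_n^q,\qquad\text{so that}\quad\ep_{n+1}^3=\ep_n^3h_n^{1/8}.\]
We estimate only derivatives up to a fixed order. The letter $P$ denotes quantities bounded by a fixed power of $n$. Note that $e^P\le h_n^{-\gamma}$ for any given $\gamma>0$ when $n$ is large.

\step{The layers}
Let $\chi$ and $G_0$ be as in the proof of Lemma~\ref{lem:abs}. For $\delta=\delta_n$ and $\sigma\in\{\tau_n+20\delta,\tau_n+50\delta\}$ we take the gas
\[e^{-n-10t}\,\chi\Big(\frac{t-x\cdot\omega-\sigma}\delta\Big)\,\chi\Big(\frac{|x\wedge\omega|^2}{\delta^2}\Big)\,G_0\Big(\frac{x\cdot\omega}\delta\Big).\]
It is supported where $|\psi-\sigma|\le10\delta$, and it decays along rays at rate at least $10$. Its density is at least $e^{-n}/P$ where $|\psi-\sigma|\le\delta/2$. Let $g$ be the sum of all these densities.

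\step{The packets and the fields they generate}
Let $b_n$ be the density of an absorber with vertex $0$, $\lambda=10$ and $r_0=2h_n$. We take $\zeta$ equal to one on $\tau_n+[78,82]\delta_n$ and supported in $\tau_n+[77,83]\delta_n$. Choose a smooth profile with $\av\Pi=0$ and $\av{\Pi^3}=1$. Choose nonzero bump functions $a_1\ge0$ on $[79,81]$ and $a_2\ge0$ on the directions of the cone. The function
\[W_n^0=\ep_n\,a_1\Big(\frac{\psi-\tau_n}{\delta_n}\Big)a_2\Big(\frac x{|x|}\Big)\frac1{|x|}\exp\Big(-\frac32\int_{|x|}^\infty b_n\,dr\Big)\Pi(\theta)\]
solves $2\LL W+3b_nW=0$. Let $m_n=\av{(W_n^0)^3}$, and let $c_n$ be the solution of
\[\Box c_n+3g\,\partial_tc_n=-m_n\]
that vanishes for $\psi\ge\tau_n+81\delta_n$. We compare it with the advanced potential
\[c_n^0(t,x)=-\frac1{4\pi}\int\frac{m_n(t+|x-y|,y)}{|x-y|}\,dy .\]
This potential and its time derivatives are bounded by $P\ep_n^3\log(1/h_n)/\max\{|x|,h_n\}$.

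When $\psi\le\tau_n+70\delta_n$, only points with $|y|\ge4\delta_n$ contribute to the integral, and there the exponential in $W_n^0$ equals one. On each half-line from the origin we use the variable $\sigma=t+|x-y|+|y|$, for which
\[\frac{d|y|}{|y|\,|x-y|}=\frac{2\,d\sigma}{(\sigma-t)^2-|x|^2}.\]
We find
\[c_n^0(t,x)=-\frac{\ep_n^3}{2\pi}\int_{S^2}a_2^3\,d\omega\int\frac{a_1((\sigma-\tau_n)/\delta_n)^3}{(\sigma-t)^2-|x|^2}\,d\sigma .\]
In this region, therefore, $|\partial_tc_n^0|\ge\ep_n^3/P$, and the derivatives of $c_n^0$ are bounded by $P\ep_n^3$.

By backward energy estimates, the derivatives of $c_n-c_n^0$ are bounded by $P\ep_n^3$ everywhere. In $I_n(0,100)$ they are bounded by $e^{-n}P\ep_n^3$, because only the two layers of this slab matter there. Hence $u^0=\sum c_n$ satisfies, on both layers of the $n$-th slab,
\begin{equation}\label{eq:v0}
|v^0|\ge\ep_n^3/P,\qquad|\nabla_{t,x}v^0|\le P\ep_n^3 .
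\end{equation}

Let $A_n$ be the band $\{|\psi-\tau_n-20\delta_n|\le\delta_n/4\}$. As in \eqref{eq:barrier}, we subtract from $g$ the function $(v^0)^2/3$, multiplied by a cut-off that equals one on $A_n$ and is supported in the doubled band. This has a negligible effect on the margin. Now $u^0$ is an exact solution on each $A_n$. We take as $b$ the sum of this modified density and of all the $b_n$.

\step{Correction between two bands}
We work between $A_n$ and the outer edge of $A_{n+1}$, and we cut off everything else. We write $h=h_n$ and $\ep=\ep_n$.

The term $3b_nv^0$ has not been taken into account so far. The time derivatives of $b_n$ are at most $Ph^{1/4}|x|^{-5/4}$. Hence $3b_nv^0$ and its time derivatives are bounded by $\ep^3h^{1/5}$ in $L^{6/5}\subseteq H^{-1}$, and by $\ep^3h^{-3}$ in $L^2$. Let $z$ be the forward solution of $\Box z+3bz_t=-3\vartheta b_nv^0$. By Remark~\ref{rmk:stab}(c) and elliptic estimates, the time derivatives of $z$ are bounded by $\ep^3h^{-4}$ everywhere, and $[z]_{A_{n+1}}\le e^P\ep^3h^{1/5}$.

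Let $W^1$ be the solution of $2\LL W^1+3b_nW^1=m_n-(W_n^0)^3$ that vanishes on $|x|=5$. It is $O(\ep^3h^{-C})$, together with its time derivatives. Then $(u^0+z,\,W_n^0+W^1)$ is an approximate solution with errors $O(\ep^5h^{-C})$, where $C$ is absolute, and these errors vanish on $A_n$.

We apply Lemma~\ref{lem:stab} with this $h$ and with $M\le P$. If $q$ is large, the correction is at most $\ep^3h$. We obtain an exact solution $\tilde u$, which coincides with $u^0$ on $A_n$ and satisfies
\[[\tilde u-u^0]_{A_{n+1}}\le\ep_n^3h_n^{1/6}=\ep_{n+1}^3h_n^{1/24}.\]
We join $\tilde u$ to $u^0$ inside $A_{n+1}$ by means of \eqref{eq:barrier}. By \eqref{eq:v0}, the coefficient changes in $C^1$ by at most $Ph_n^{1/24}$, which is negligible with respect to $e^{-n}/P$. On the second layer of the $n$-th slab $z$ and the correction are $O(\ep^3h)$, because $z$ vanishes there. So $v$ does not vanish on any of the bands.

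The region inside $A_{n_0}$ is treated in the same way, with no packet and with an error $O(\ep_{n_0}^9)$. The corrections corresponding to different $n$ have disjoint supports, and together they define the required solution. Properties (1)--(3) follow from the bounds above.
\end{proof}

\subsection{Main result}

\begin{thm}[Finite time extinction]\label{thm:main}
For every $T>0$ there is a nonzero finite energy solution of $u_{tt}-\Delta u+u_t^3=0$ in $[0,\infty)\times\re^3$ whose support is contained in the cone $\{|x|\le T-t\}$.
\end{thm}

\begin{proof}
The equation is invariant under $u\mapsto\lambda^{-1/2}u(\lambda t,\lambda x)$, so it is enough to consider $T=T_0$. Let $u^\flat$ be the solution given by Proposition~\ref{prop:base}. Since $v^\flat(0)$ is not zero on the first band, we can choose $\varphi$ supported there with $\int v^\flat(0)\varphi\,dx=1$.

\step{The iteration}
We construct solutions $u_n$ of the relaxed system with the following two properties.
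\begin{itemize}
\item For $\psi\ge\tau_n+30\delta_n$ the solution, the packets and the coefficient are those of Proposition~\ref{prop:base}.
\item For $\psi\le\tau_n+40\delta_n$ there are no packets and $u_n$ is smooth. The coefficient there is the density $b_n$ of a gas with margin $1$, and $\|b_n\|_{L^\infty L^2}\le Ce^{-n}$.
\end{itemize}
We start with $u_{n_0}=u^\flat$, and we pass from $u_n$ to $u_{n+1}$ in two steps, localizing each of them as in Remark~\ref{rmk:local}.

First we apply Proposition~\ref{prop:gas} to the gas $b_n$, with $\tau=\tau_n+30\delta_n$ and $\tau'=\tau_n+35\delta_n$. The new solution is as close as we wish to the old one on the band contained in $I_n(40,60)$. We join the two solutions there by Lemma~\ref{lem:barrier}.

Then we apply Proposition~\ref{prop:wkb} to the packet in $I_n(75,85)$, and Remark~\ref{rmk:trunc} to its absorber. The absorber becomes a gas with margin $2$, because $|v|\le1$ on its support. The other gases are supported away from the packet, so that their margins change as little as we wish. We join the result to $u^\flat$ in the band contained in $I_{n+1}(10,30)$.

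This defines $u_{n+1}$. Its gas consists of the arbitrarily small gas produced in the first step, of one truncated absorber, and of two layers. Hence the two properties hold with a constant $C$ independent of $n$. Moreover we can arrange that
\begin{equation}\label{eq:incr}
\|\nabla_{t,x}(u_{n+1}-u_n)(0)\|_{L^2}\le Ce^{-n/2},\qquad\Big|\int(v_{n+1}-v_n)(0)\,\varphi\,dx\Big|\le2^{-n}.
\end{equation}

\step{Passage to the limit}
Let $\hat u_n$ be $u_n$ multiplied by a cut-off that passes from one to zero in $I_n(32,38)$. By statement (3) of Proposition~\ref{prop:base}, it is a smooth solution in $[0,3)\times\re^3$ of
\[\Box\hat u_n+\hat v_n^3=f_n-3b_n\hat v_n,\qquad\|f_n\|_{L^\infty L^2}\to0 .\]
By the same statement and \eqref{eq:incr}, the initial data of $\hat u_n$ converge in the energy space, and the limit is not zero.

The energy identity shows that $\hat v_n$ is bounded in $L^4$. Therefore the right-hand sides $g_n=f_n-3b_n\hat v_n$ tend to zero in $L^{4/3}$. For $z=\hat u_n-\hat u_m$, monotonicity gives
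\[\frac12\|\nabla_{t,x}z(t)\|_{L^2}^2+\frac14\int_0^t\!\!\int z_t^4\le\frac12\|\nabla_{t,x}z(0)\|_{L^2}^2+\int_0^t\!\!\int|g_n-g_m|\,|z_t| .\]
So $\hat u_n$ converges in the energy space, uniformly in time, and $\hat v_n$ converges in $L^4$. The limit is a nonzero finite energy solution supported in $\{\psi\le T_0\}$. We extend it by zero for $t\ge3$.
\end{proof}

\begin{cor}\label{cor:domain}
Let $\Omega\subseteq\re^3$ be any nonempty open set, and let $T>0$. Then the Dirichlet problem for \eqref{eq:main} has a finite energy solution with $E(0)>0$ and $E(t)=0$ for all $t\ge T$. In particular, the semigroup generated by \eqref{eq:main} is not injective at any positive time.
\end{cor}

\begin{proof}
Take a small enough cone in Theorem~\ref{thm:main}, and translate it into $\Omega$.
\end{proof}

Reversing time, we obtain the following statement for the equation with a source.

\begin{cor}
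The Cauchy problem for $u_{tt}-\Delta u=u_t^3$ in $[0,T]\times\re^3$, with zero initial data, has a nonzero solution that is continuous with values in the energy space and satisfies $u_t\in L^4$.
\end{cor}

\section{Negative results and open problems}\label{sec:open}

Corollary~\ref{cor:domain} rules out every lower bound for the energy that would be valid for all nonzero solutions of \eqref{eq:main}. It also shows that the second question in \cite[Problem~4.1]{HPr} has a positive answer when $N=3$ and $\alpha=2$, for every domain. It says nothing about the first question.

Our initial data have finite energy, and we do not claim more regularity for them. Some loss is to be expected, in view of the polynomial lower bounds for strong solutions reported in \cite[Section~4]{HPr}.

\begin{open}
Is there a nonzero strong solution of \eqref{eq:main} whose energy decays faster than $1/t$?
\end{open}

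We used the cubic power in order to describe a gas by a single linear coefficient. We used the third dimension in Lemma~\ref{lem:abs}, where the gas has to converge toward a line. The absorption of oscillations at a focus \cite{JMR} suggests that the natural condition is $(N-1)\alpha>2$.

\begin{open}
Does \eqref{eq:alpha} have nonzero solutions that vanish in finite time whenever $(N-1)\alpha>2$, and in particular when $N=2$? Does backward uniqueness hold for smaller exponents?
\end{open}

Finally, our proof does not cover the equations with a dominating restoring force that are studied in \cite{GGH}.

\begin{thebibliography}{99}\small
\bibitem{CR} R.~Carles, J.~Rauch, Focusing of spherical nonlinear pulses in $\re^{1+3}$, \emph{Proc. Amer. Math. Soc.} 130 (2002), 791--804.
\bibitem{CC} C.~Castro, S.~J.~Cox, Achieving arbitrarily large decay in the damped wave equation, \emph{SIAM J. Control Optim.} 39 (2001), 1748--1755.
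\bibitem{DS} C.~De Lellis, L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009), 1417--1436.
\bibitem{FHS} P.~Freitas, N.~Hefti, P.~Siegl, The damped wave equation with singular damping, arXiv:2002.03440.
\bibitem{GGH} M.~Ghisi, M.~Gobbino, A.~Haraux, Universal bounds for a class of second order evolution equations and applications, \emph{J. Math. Pures Appl.} 142 (2020), 184--203.
\bibitem{H09} A.~Haraux, $L^p$ estimates of solutions to some non-linear wave equations in one space dimension, \emph{Int. J. Math. Model. Numer. Optim.} 1 (2009), 146--154.
\bibitem{HPr} A.~Haraux, Some simple problems for the next generations, arXiv:1512.06540.
\bibitem{HT} A.~Haraux, L.~Tebou, Energy decay estimates for the wave equation with supercritical nonlinear damping, arXiv:2204.11494.
\bibitem{HZ} A.~Haraux, E.~Zuazua, Decay estimates for some semilinear damped hyperbolic problems, \emph{Arch. Rational Mech. Anal.} 100 (1988), 191--206.
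\bibitem{Ho} L.~H\"ormander, Non-uniqueness for the Cauchy problem, in \emph{Lecture Notes in Math.} 459, Springer, 1975, 36--72.
\bibitem{JMR} J.-L.~Joly, G.~M\'etivier, J.~Rauch, Focusing at a point and absorption of nonlinear oscillations, \emph{Trans. Amer. Math. Soc.} 347 (1995), 3921--3969.
\bibitem{LS} J.-L.~Lions, W.~A.~Strauss, Some non-linear evolution equations, \emph{Bull. Soc. Math. France} 93 (1965), 43--96.
\bibitem{Na} M.~Nakao, Asymptotic stability of the bounded or almost periodic solution of the wave equation with nonlinear dissipative term, \emph{J. Math. Anal. Appl.} 58 (1977), 336--343.
\bibitem{VM} J.~Vancostenoble, P.~Martinez, Optimality of energy estimates for the wave equation with nonlinear boundary velocity feedbacks, \emph{SIAM J. Control Optim.} 39 (2000), 776--797.
\end{thebibliography}

\end{document}
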